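# On Approximating Frequency Moments and Entropy of Random Data Streams with Bounded Memory

Claude

*Autonomous unpublished manuscript*

## Abstract

Independent samples from an unknown distribution on $D$ symbols are read once, using $m$ bits of memory. We determine how many samples are needed to estimate the Shannon entropy within $\pm\epsilon$. For every $m\ge C\log(D/\epsilon)$ the answer is, up to absolute constants,

$$\frac{D}{\epsilon^2m}+\frac{D}{\epsilon\log\min(m,D)}+\frac{\log^2D}{\epsilon^2}.$$

The same formula governs the $\alpha$th frequency moment, at relative error $\Delta\epsilon$, when $\alpha=1\pm\Delta$ and $\Delta\le1/\log(D/\epsilon)$. Earlier work treated two extremes: unbounded memory, where the answer was known, and a constant number of words, where the known bounds differed by a factor of about $1/\epsilon$.

There are two parts to the work.

1. **Lower bounds for all one-pass algorithms.**
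   - The first term is necessary. This proves the $\epsilon^{-2}$ dependence conjectured by Aliakbarpour, McGregor, Nelson and Waingarten [2]. The bound extends to all $0<\alpha\le2$.
   - The second term is necessary. For fixed $\epsilon$, the optimal sample size $O(D/\log D)$ therefore requires $D^{\Omega(1)}$ bits, which answers a question of Acharya, Bhadane, Indyk and Sun [1].
   - The same method gives a lower bound for uniformity testing at every memory size and sample size.
2. **Estimators that attain the bound.** We combine three estimators, each suited to a range of recurrence times. For fixed $\epsilon$, a constant number of words already allows $O(D/\log\log D)$ samples.

# 1 Introduction

Li [15] introduced skewed stable random projections for the frequency moments of non-negative streams, and found that the moments become much easier to approximate as $\alpha\to1$. The main use of this limit is entropy estimation [7, 11, 16]. On worst-case insertion-only streams, additive error $\epsilon$ in the entropy costs about $\epsilon^{-2}$ bits [12].

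Often the stream is a sample from a source, and the entropy of the source is what one wants. Reading more data can then replace memory. This paper finds the rate of exchange.

The stream consists of $n$ independent samples from a distribution $p$ on $[D]$. Between samples, an algorithm keeps one of $2^m$ states. For every $p$, it must be correct with probability at least $2/3$. In the lower bounds, the transitions and the output may depend arbitrarily on the position in the stream and on a free random string. Our estimators need neither freedom, and their memory includes all counters, seeds and work space.

Logarithms are natural unless a base is shown. The letters $c$ and $C$ denote positive absolute constants.

## 1.1 Moments and Entropy near $\alpha=1$

The $\alpha$th frequency moment and the Rényi entropy are

$$F_{(\alpha)}=\sum_ip_i^\alpha,\qquad H_\alpha=\frac{\log F_{(\alpha)}}{1-\alpha},$$

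and $H_1$ is the Shannon entropy. Put $\Delta=|\alpha-1|$. Additive error $\epsilon$ in $H_\alpha$ corresponds to relative error $\Theta(\Delta\epsilon)$ in $F_{(\alpha)}$.

It is convenient to work with the Tsallis entropy

$$T=\sum_if(p_i),\qquad f(v)=v\,\ell(v),\qquad \ell(v)=\int_v^1x^{\alpha-2}dx.$$

We have $T=\int_0^{H_\alpha}e^{(1-\alpha)t}dt$. If $\Delta\log D\le1$, then $0\le T\le e\log D$, and additive errors in $T$ and $H_\alpha$ agree within a factor $e$. We also use the identity

$$f(ab)=a^\alpha f(b)+bf(a).\tag{1}$$

## 1.2 Estimation with Unbounded Memory

Valiant and Valiant [20] showed that the Shannon entropy can be estimated from $O(D/\log D)$ samples when $\epsilon$ is fixed. Wu and Yang [21] and Jiao, Venkat, Han and Weissman [13] found the optimal sample size,

$$\Theta\left(\frac{D}{\epsilon\log D}+\frac{\log^2D}{\epsilon^2}\right).$$

Their estimators are computed from the full histogram.

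## 1.3 Estimation with Bounded Memory

Trade-offs between samples and space were studied in [6, 8]. For entropy, Acharya et al. [1] used $O(1)$ words and $D\epsilon^{-3}\,\mathrm{polylog}(1/\epsilon)$ samples. They asked whether the optimal sample size can be reached with polylogarithmic space, or with $D^\gamma$ space for some $\gamma<1$. Aliakbarpour et al. [2] reduced the sample size to $D\epsilon^{-2}\,\mathrm{polylog}(1/\epsilon)$. They conjectured that this is optimal for $O(1)$ words, up to $\mathrm{polylog}(1/\epsilon)$ factors.

The closest lower bound we know is due to Diakonikolas, Gouleakis, Kane and Rao [9]. Testing whether $p$ is uniform or $\delta$-far from uniform requires $nm=\Omega(D/\delta^2)$. They obtained $nm=\Omega(D\log D/\delta^4)$ under restrictions that include $n\le D^{0.9}$.

For entropy, the general bound of [9] yields $nm=\Omega(D/\epsilon)$. Their hard instance cannot yield $D/\epsilon^2$: a random linear projection solves it with logarithmic memory and $O(D/\epsilon)$ samples.

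## 1.4 Summary of Results

Throughout, $\bar m=m+\log(n+1)$.

### 1.4.1 The optimal sample size, for $\alpha$ near $1$

**Theorem 1** *There are absolute constants $C,D_0,\epsilon_0$ with the following property. Suppose*

$$D\ge D_0,\qquad 0<\epsilon\le\epsilon_0,\qquad \Delta\le\frac1{\log(D/\epsilon)},\qquad m\ge C\log(D/\epsilon).$$

*The least number of samples with which an $m$-bit algorithm can estimate $H_\alpha$ within $\pm\epsilon$ is*

$$\Theta\left(\frac{D}{\epsilon^2m}+\frac{D}{\epsilon\log\min(m,D)}+\frac{\log^2D}{\epsilon^2}\right).\tag{2}$$

Two cases answer the questions above.

- With $O(1)$ words and $\epsilon\ge1/D$, the sample size is $\Theta\big(\frac{D}{\epsilon^2\log D}+\frac{D}{\epsilon\log\log D}\big)$. So the conjecture of [2] holds up to a factor $\log D$, and it holds as stated when $\epsilon\le D^{-\Omega(1)}$. For fixed $\epsilon$ it overestimates the sample size by a factor $\log\log D$.
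- For fixed $\epsilon$, any memory $D^\gamma$ with $\gamma>0$ allows $O(D/\log D)$ samples, and memory $D^{o(1)}$ does not.

### 1.4.2 The lower bound for $0<\alpha\le2$

**Theorem 2** *Let $D\ge2$, $0<\alpha\le2$ and $\epsilon\le\alpha/144$. Any algorithm that estimates $H_\alpha$ within $\pm\epsilon$ satisfies*

$$\bar m\left(1+\frac nD\right)\ge\frac{c\,\alpha^2}{\epsilon^2}.$$

*For $\alpha\ne1$ and relative error $\epsilon\le\alpha\Delta/300$ in $F_{(\alpha)}$, the right side becomes $c\,\alpha^2\Delta^2/\epsilon^2$.*

### 1.4.3 The lower bound for uniformity testing

**Theorem 3** *Let $D\ge D_0$ be even and $\delta\le1/10$. Any algorithm that distinguishes the uniform distribution from all distributions at total variation distance at least $\delta$ from it satisfies*

$$n\ge c\min\left\{\frac{D}{\delta^2\sqrt{\bar m}},\ \frac{D}{\delta^4\,\bar m\log D}\right\}.$$

Up to logarithmic factors, these are the sample sizes of the two known kinds of testers. One hashes the alphabet to about $m$ symbols, and the other counts collisions with stored samples [5, 9].

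# 2 The Information in the Memory State

Each lower bound compares the probability of an output event under two priors on $p$. We fix the random string and bound the difference for every fixed string.

Add the number of samples read to the state, and freeze the state after $n$ samples. The algorithm is now a deterministic automaton with at most $e^{\bar m}$ states.

Let each symbol $a$ arrive according to an independent Poisson process of rate $\lambda_a$, and let $M_t$ be the state at time $t$. The successive symbols are independent samples from the distribution proportional to $(\lambda_a)$. We always run until the expected number of arrivals is at least $2n+200$. By Chebyshev's inequality, fewer than $n$ samples arrive with probability at most $0.02$.

The first Lemma is the standard level-one inequality.

**Lemma 1** *Let $W_1,\dots,W_K$ be independent, with $\mathrm Ee^{sW_i}\le e^{s^2v/2}$ for all real $s$. If $M$ takes at most $e^{\bar m}$ values, then*

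$$\mathrm E\sum_i\mathrm E[W_i\mid M]^2\le2v\min(\bar m,K).$$

The second says that two short messages reveal little about an inner product. It is a simple relative of the bound of Hadar, Liu, Polyanskiy and Shayevitz [10] for estimating correlations.

**Lemma 2** *Let $\xi$ and $x$ be uniform in $\{\pm1\}^K$, with $x$ independent of the pair $(\xi,M')$. Let $M$ be a function of $(M',x)$. If $M'$ and $M$ each take at most $e^{\bar m}$ values, then*

$$\mathrm E\Big(\mathrm E\big[\langle\xi,x\rangle\mid\xi,M',M\big]^2\Big)\le8\bar m.$$

**Proof of Lemmas 1 and 2:** See Appendix A. □

The next Lemma is where the single pass is used. A statistic with no linear part depends on repeated occurrences of symbols, and an earlier occurrence can affect the output only through the memory.

Fix the rates and the initial state. Partition the symbols into groups, and let $X_i(t)$ be the vector of counts of group $i$ at time $t$. Let $h_i$ be a function of polynomial growth with $\mathrm Eh_i(X_i(R))=0$. For a symbol $a$ in group $i$, put

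$$\psi_a(t)=\mathrm E\big[h_i(X_i(R)+e_a)-h_i(X_i(R))\ \big|\ X_i(t)\big].$$

**Lemma 3** *The variable $G=\mathrm E\big[\sum_ih_i(X_i(R))\mid M_R\big]$ satisfies*

$$\mathrm EG^2\le\int_0^R\sum_a\lambda_a\,\mathrm E\big(\mathrm E[\psi_a(t)\mid M_t]^2\big)\,dt.\tag{3}$$

*Suppose further that each group with $h_i\neq0$ has at most two symbols, both of rate at most $\lambda$. Suppose also that all increments $h_i(X_i(R)+e_a)-h_i(X_i(R))$ have mean zero and absolute value at most $B$. Then*

$$\mathrm EG^2\le4\lambda RB^2\min(\bar m,D).\tag{4}$$

**Proof:** See Appendix B. □

# 3 The Lower Bound $D/(\epsilon^2m)$

We use Paninski's paired distributions [18], but with a bias of constant size. Let $K=\lfloor D/2\rfloor$. The symbols are pairs $(i,x)\in[K]\times\{\pm1\}$. Draw $\xi$ uniformly from $\{\pm1\}^K$, and give $(i,x)$ the rate

$$\frac{1+\sigma\xi_ix}2,\qquad\frac14\le\sigma\le\frac12.$$

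The entropy depends on $\sigma$ alone.

An observer who knows $\xi$ gains Fisher information of order $K$ about $\sigma$ in each unit of time. We show that the automaton gains only $O(\bar m)$. The proof splits the score of a unit interval into two parts. One comes from pairs that occur exactly once and is handled by Lemma 2. The remainder has no linear part and is handled by Lemma 3.

**Lemma 4** *Let $R$ be a positive integer, and let $P(\sigma)$ be the probability, averaged over $\xi$, that $M_R$ lies in a given set. Then $|P'(\sigma)|\le C\sqrt{\bar mR}$.*

**Proof:** See Appendix C. □

**Proof of Theorem 2:** For $0<\alpha\le2$ and $1/4\le\sigma\le1/2$,

$$-\frac{dH_\alpha}{d\sigma}=\frac{\alpha\int_{1-\sigma}^{1+\sigma}y^{\alpha-2}dy}{(1+\sigma)^\alpha+(1-\sigma)^\alpha}\ge\frac{\alpha\cdot2/9}{5/2}\ge\frac\alpha{12}.$$

So the entropies at $\sigma_0=1/4$ and $\sigma_1=1/4+36\epsilon/\alpha$ differ by at least $3\epsilon$.

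Take $R=\lceil(2n+200)/K\rceil=O(1+n/D)$. Comparing the output with the midpoint of the two entropies gives $|P(\sigma_1)-P(\sigma_0)|\ge1/3-0.04$. Lemma 4 then gives $\bar mR\ge c\alpha^2/\epsilon^2$.

Relative error $\epsilon\le1/2$ in $F_{(\alpha)}$ gives additive error at most $2\epsilon/\Delta$ in $H_\alpha$, which proves the last claim. □

# 4 The Lower Bound $D/(\epsilon\log m)$

Wu and Yang [21] use two priors on the rate of a symbol whose first $L$ moments agree. Each symbol then contributes about $2^{-L}$ to the statistical distance, so $L$ must be of order $\log D$. With Lemma 3, it is enough to take $L$ of order $\log m$.

The priors follow their construction. They rest on the following variant of their approximation bound.

**Lemma 5** *There is an absolute constant $\eta_0\in(0,1/2)$ with the following property. Let $L\ge1$ and $\eta=\eta_0/L^2$. Let $g$ be continuously differentiable on $[\eta,1]$, with $1/e\le-xg'(x)\le e$. Then some signed measure $\nu$ on $[\eta,1]$ of total variation $1$ annihilates all polynomials of degree at most $L$ and has $\int g\,d\nu\ge1$.*

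**Proof:** See Appendix D. □

**Lemma 6** *Under the assumptions of Theorem 1, if $\epsilon\ge1/D$, every correct algorithm has $n\ge cD/(\epsilon\log\min(m,D))$.*

**Proof:** See Appendix E. □

**Proof of the lower bound in Theorem 1:** The third term of (2) holds even with unbounded memory, by the two-point argument of [21]. Put $K=D-1$ and $p=(1-s,s/K,\dots,s/K)$ with $s\in[1/3,2/3]$. By (1),

$$T=f(1-s)+K^{1-\alpha}f(s)+s\,\ell(1/K),$$

so $dT/ds\ge c\log D$. A change of $O(\epsilon/\log D)$ in $s$ moves $T$ by $6\epsilon$. The two distributions have Kullback–Leibler divergence $O(\epsilon^2/\log^2D)$, so $n\ge c\log^2D/\epsilon^2$.

The second term follows from Lemma 6 when $\epsilon\ge1/D$. Otherwise it is dominated by the third.

For the first term we may assume $n\le D/\epsilon^2$, so that $\bar m=O(m)$. Theorem 2 gives $m(1+n/D)\ge c/\epsilon^2$. If $m\le c/(2\epsilon^2)$, then $n\ge cD/(2\epsilon^2m)$. If not, the first term is $O(D/(\epsilon\sqrt m))$, and it is dominated by the second. □

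# 5 The Estimators

We work under the assumptions of Theorem 1. If $m>D$, use $D$ in place of $m$ for the table sizes below. All real numbers are kept to precision $(\epsilon/D)^{C}$. This takes $O(\log(D/\epsilon))$ bits and causes negligible error.

The binomial series gives

$$T=\sum_{j\ge1}c_jU_j,\qquad U_j=\sum_ip_i(1-p_i)^j,\qquad c_j=\frac1j\prod_{l=1}^{j-1}\Big(1+\frac{1-\alpha}l\Big).$$

Here $U_j$ is the probability that a sample does not recur in the next $j$ steps. This expansion is used in [22], and recurrence times are used in [1, 2].

We have $0<c_j\le(ej)^\Delta/j$. In particular,

$$c_j\le C/j\qquad\text{for }j\le J=\lceil(D/\epsilon)^2\rceil.\tag{5}$$

Let $L=\lfloor\frac18\log_2m\rfloor$. Let $N$ be a power of two within a factor $2$ of $C_1D/(\epsilon L)$, where $C_1$ is a large constant. Split the series into the blocks and the tail

$$T_t=\sum_{j=t}^{2t-1}c_jU_j\quad(t=1,2,4,\dots,N/2),\qquad T_{\ge N}=\sum_{j\ge N}c_jU_j.$$

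Each estimator watches only a random set of symbols. Pad the alphabet to $\mathbb Z_q$, for a prime $q\in[D,2D]$. A *window of size $u$* is the preimage $\mathcal B$ of $\{0,\dots,u-1\}$ under a random invertible affine map. It takes $O(\log D)$ bits to describe.

Put $\rho=u/q$. A symbol lies in $\mathcal B$ with probability $\rho$, and two distinct symbols do so with probability $\frac{u(u-1)}{q(q-1)}\le\rho^2$. Hence, for all real $v_i$,

$$\mathrm{Var}\Big(\sum_{i\in\mathcal B}v_i\Big)\le2\rho\sum_iv_i^2.\tag{6}$$

## 5.1 The reservoir estimator, for $t\le q$

Storing a sample takes $\log_2q$ bits. Inside a small window it takes far fewer. Put

$$w=\min\Big(t,\Big\lceil\frac m{\log_2(2q/t)}\Big\rceil\Big),\qquad u=\lceil wq/t\rceil.$$

1. Read $t$ samples. Count the number $Y$ that fall in $\mathcal B$, and keep a uniform subset of $\min(w,Y)$ of them by reservoir sampling, as in [3].
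2. Read $2t-1$ more samples. When a symbol occurs, delete all its copies from the reservoir. Let $r_j$ be the size of the reservoir after $j$ of these samples.
3. Return $\displaystyle\frac{\max(1,Y/w)}{\rho t}\sum_{j=t}^{2t-1}c_jr_j$.

**Lemma 7** *This estimator is unbiased for $T_t$, has variance $O(1/w)$, and uses $O(m)$ bits.*

**Proof:** See Appendix F. □

## 5.2 The singleton estimator, for $t>q$

Take $u=m$, and read $2t$ samples. For each symbol of $\mathcal B$, record whether it has occurred zero times, once, or more often. Let $s_j$ be the number of symbols of $\mathcal B$ that occur exactly once in the first $j+1$ samples. Return

$$\frac1\rho\sum_{j=t}^{2t-1}\frac{c_js_j}{j+1}.$$

**Lemma 8** *This estimator is unbiased for $T_t$, has variance $O(D^2/(t^2m))$, and uses $O(m)$ bits.*

**Proof:** See Appendix G. □

## 5.3 The Laguerre estimator, for the tail

The tail involves recurrence times longer than the stream. We extrapolate from small counts, in the spirit of [17, 21]. Put

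$$a_r(y)=y(1-y)^r,\qquad y_j=N/j,\qquad\gamma_r=\sum_{j=N}^Jc_j\,y_j^2\,a_r'(y_j).$$

Take $u=\lceil\sqrt m\rceil$ and read $N$ samples. Keep the count $X_i$ of each $i\in\mathcal B$, capped at $L$. Return

$$\frac1\rho\sum_{i\in\mathcal B}\Phi(X_i),\qquad\Phi(x)=\frac{(-1)^x}N\sum_{r<L}\gamma_r\binom rx.$$

**Lemma 9** *This estimator has root mean squared error $O(D/(NL))$ for $T_{\ge N}$, and uses $O(m)$ bits.*

**Proof:** See Appendix H. □

**Proof of the upper bound in Theorem 1:** Run the estimators one after another on fresh samples, with fresh windows, reusing the memory. Choose $C_1$ so that the error in Lemma 9 is at most $\epsilon/100$.

One run for block $t$ takes at most $3t$ samples. Let $v_t$ be its variance bound, and put $\kappa_t=tv_t$. Then

$$\kappa_t=O\Big(1+\frac{t\log(2q/t)}m\Big)\quad(t\le q),\qquad\kappa_t=O\Big(\frac{D^2}{tm}\Big)\quad(t>q).$$

Summing over powers of two gives $\Gamma=\sum_t\sqrt{\kappa_t}=O(\log D+\sqrt{D/m})$.

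For block $t$, average $\lceil100\,v_t\Gamma/(\epsilon^2\sqrt{\kappa_t})\rceil$ runs. The variances of these averages sum to at most $\epsilon^2/100$. By Chebyshev's inequality, the total is within $\epsilon/e$ of $T$ with probability at least $2/3$. Clipping it to the range of $T$ and converting gives $H_\alpha$ within $\pm\epsilon$.

The number of samples is $O(N+\Gamma^2/\epsilon^2)$, which is (2). Dividing $m$ by a constant at the start brings the memory down to $m$ bits. □

# 6 Conclusion

For the Shannon entropy and the frequency moments near $\alpha=1$, memory and samples trade at two rates. Up to about $\epsilon^{-1}\log(1/\epsilon)$ bits, doubling the memory halves the sample size. Beyond that, the sample size falls only as $1/\log m$, until it meets the bound for unbounded memory.

Some questions remain. For $\alpha$ at a constant distance from $1$, we have proved only the lower bound of Theorem 2. Theorem 3, proved in Appendix I, leaves logarithmic gaps. All our lower bounds concern a single pass.

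# A Proof of Lemmas 1 and 2

**Lemma 1.** Let $\mu=\mathrm E[W\mid M=s]$. By Jensen's inequality,

$$\Pr(M=s)\,e^{|\mu|^2/v}\le\mathrm Ee^{\langle\mu,W\rangle/v}\le e^{|\mu|^2/(2v)}.$$

So $|\mu|^2\le2v\log(1/\Pr(M=s))$. Averaging over $s$ gives $2v\bar m$. The bound in terms of $K$ follows from $\mathrm EW_i^2\le v$.

**Lemma 2.** Given $M'$, the pair $(x,M)$ is independent of $\xi$. Hence the inner conditional expectation is $\langle\xi,b\rangle$, where $b=\mathrm E[x\mid M',M]$.

Put $B_s=\mathrm E[bb^{\mathsf T}\mid M'=s]$. The quantity to bound is $\mathrm E\,\xi^{\mathsf T}B_{M'}\xi$. Jensen's inequality gives $0\preceq B_s\preceq I$, and Lemma 1 gives $\mathrm{tr}\,B_s\le2\bar m$.

For a standard Gaussian vector $z$,

$$\mathrm Ee^{\xi^{\mathsf T}B_s\xi/4}=\mathrm Ee^{\langle B_s^{1/2}z,\,\xi\rangle/\sqrt2}\le\mathrm Ee^{z^{\mathsf T}B_sz/4}=\det(I-B_s/2)^{-1/2}\le e^{\mathrm{tr}B_s/2}\le e^{\bar m}.$$

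Therefore

$$\exp\Big(\tfrac14\mathrm E\,\xi^{\mathsf T}B_{M'}\xi\Big)\le\sum_s\mathrm Ee^{\xi^{\mathsf T}B_s\xi/4}\le e^{2\bar m}.$$

# B Proof of Lemma 3

The processes $\mathrm E[G\mid M_t]$ and $\sum_i\mathrm E[h_i(X_i(R))\mid X_i(t)]$ are mean-zero martingales in the filtration of the stream.

If symbol $a$ arrives at time $t$, the second jumps by $\psi_a(t-)$. The first jumps by an amount $\zeta_a(t-)$, where $\zeta_a(t)$ is a function of $t$ and $M_t$ alone. The covariance formula for Poisson martingales (see [14]) gives

$$\mathrm EG^2=\mathrm E\Big[G\sum_ih_i\Big]=\int_0^R\sum_a\lambda_a\mathrm E[\zeta_a(t)\psi_a(t)]\,dt,\qquad\mathrm EG^2=\int_0^R\sum_a\lambda_a\mathrm E\,\zeta_a(t)^2\,dt.$$

In the first integral we may replace $\psi_a(t)$ by $\mathrm E[\psi_a(t)\mid M_t]$. The Cauchy–Schwarz inequality then gives (3).

For (4), choose one symbol from each group. The corresponding variables $\psi_a(t)$ are independent, have mean zero, and are bounded by $B$. By Hoeffding's lemma, Lemma 1 applies with $v=B^2$. Two such choices cover all the symbols that contribute.

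# C Proof of Lemma 4

Put $s_i(x)=\xi_ix/(1+\sigma\xi_ix)$, so $|s_i(x)|\le2$. Each pair has total rate $1$. Given $\xi$, the score for $\sigma$ of the arrivals in $(r-1,r]$ is therefore $\sum_i\varphi_i$, where $\varphi_i$ is the sum of $s_i(x)$ over the arrivals $(i,x)$ in that interval.

Given $\xi$, the states $M_0,\dots,M_R$ form a Markov chain. Its score is $\sum_rZ_r$, with

$$Z_r=\mathrm E\Big[\sum_i\varphi_i\ \Big|\ \xi,M_{r-1},M_r\Big].$$

The $Z_r$ are martingale differences, so $P'(\sigma)^2\le\sum_r\mathrm EZ_r^2$. It remains to show $\mathrm EZ_r^2=O(\bar m)$.

Fix $r$ and write $\varphi_i=\chi_i+h_i$, where

$$\chi_i=e\,\varphi_i\cdot\mathbf 1\{\text{pair }i\text{ has exactly one arrival in }(r-1,r]\}.$$

**The part $h_i$.** Condition on $\xi$ and $M_{r-1}$. Since $\sum_x\frac{1+\sigma\xi_ix}2s_i(x)=0$, both $\varphi_i$ and $\chi_i$ have mean zero.

Add one arrival $(i,x)$. Then $\varphi_i$ increases by $s_i(x)$. The new value of $\chi_i$ is $e\,s_i(x)$ if the pair had no arrivals, which has probability $1/e$, and it is zero otherwise. So the mean increase of $\chi_i$ is also $s_i(x)$.

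The increments of $h_i$ thus have mean zero, and they are bounded by $2+2e<8$. By (4),

$$\mathrm E\Big(\mathrm E\Big[\sum_ih_i\ \Big|\ \xi,M_{r-1},M_r\Big]^2\Big)\le256\,\bar m.$$

**The part $\chi_i$.** Generate the sign of each arrival of pair $i$ as follows. With probability $\sigma$, copy $\xi_i$. Otherwise use a *fresh* uniform sign. Let $A$ be the set of pairs that have exactly one arrival in the interval and whose sign $x_i$ is fresh.

Given $\xi$ and the stream, a lone arrival $(i,x)$ is fresh with probability $(1-\sigma)/(1+\sigma\xi_ix)$. Hence

$$\mathrm E\Big[\sum_i\chi_i\ \Big|\ \xi,M_{r-1},M_r\Big]=\frac e{1-\sigma}\,\mathrm E\big[\langle\xi_A,x_A\rangle\ \big|\ \xi,M_{r-1},M_r\big].$$

Let $\mathcal C$ consist of the coordinates of $\xi$ outside $A$, together with all the randomness of the interval except the signs $x_A$. That randomness comprises the times, the pair indices, the copy decisions and the other fresh signs.

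The randomness of the interval is independent of $(\xi,M_{r-1})$. So, given $\mathcal C$:

- $\xi_A$ and $x_A$ are uniform;
- $x_A$ is independent of $(\xi_A,M_{r-1})$;
- $M_r$ is a function of $(M_{r-1},x_A)$.

Conditioning additionally on $\mathcal C$ can only increase the second moment of the last conditional expectation. Lemma 2 therefore bounds the second moment of the displayed quantity by $(2e)^2\cdot8\bar m$.

The two parts together give $\mathrm EZ_r^2=O(\bar m)$.

# D Proof of Lemma 5

By Hahn–Banach duality, it suffices to show that no polynomial $P$ of degree at most $L$ has $|P-g|\le1$ on $[\eta,1]$. Suppose one does.

Put $x_0=1/L^2$ and $x^+=(x+x_0)/(1+x_0)\in[x,1]$. Let $Q(x)=P(x)-P(x^+)$. Since $x^+/x\le1+1/\eta_0$ on $[\eta,1]$, we have there

$$|Q|\le B:=e\log(1+1/\eta_0)+2.$$

Let $x_1=\sqrt{\eta_0}\,x_0$. Markov's inequality for the derivative of a polynomial gives

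$$|Q(\eta)-Q(x_1)|\le\frac{2L^2B}{1-\eta}\,x_1\le4B\sqrt{\eta_0}.$$

On the other hand, $x_1/\eta=\eta_0^{-1/2}$ and $x_1^+/\eta^+\le2$. Therefore

$$Q(\eta)-Q(x_1)\ge[g(\eta)-g(x_1)]-[g(\eta^+)-g(x_1^+)]-4\ge\frac{\log(1/\eta_0)}{2e}-e\log2-4.$$

The two bounds are incompatible when $\eta_0$ is a small enough constant.

# E Proof of Lemma 6

We may assume $n\le D/\epsilon$, so $\bar m=O(m)$. Let $L=\lceil C_2\log\min(m,D)\rceil$ for a large constant $C_2$. Put

$$K=D-1,\quad\eta=\frac{\eta_0}{L^2},\quad Y=\frac L{16},\quad y_*=4Y,\quad\Lambda=\frac{K\eta Y}{32\epsilon},\quad S=(1+16\epsilon)\Lambda.$$

Then $\Lambda=\Theta(D/(\epsilon L))$, and $S\le2\Lambda$ for $\epsilon\le1/16$. We assume $n\le\Lambda/4$ and derive a contradiction.

**The priors.** Let $g(x)=\ell(Yx/S)$. For $x\in[\eta,1]$ and large $D$, we have $\epsilon/D\le Yx/S\le1$. Hence $-xg'(x)=(Yx/S)^{\alpha-1}\in[1/e,e]$. Take $\nu$ from Lemma 5.

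Let $\tau$ be the image of $(\eta/x)\,\nu(dx)$ under $x\mapsto Yx$, plus the atom at $0$ that makes its total mass zero. Then $\tau$ is supported on $[0,Y]$, has total variation at most $2$, and annihilates polynomials of degree at most $L$. Moreover,

$$\int y\,d|\tau|=\eta Y,\qquad\int f(y/S)\,d\tau=\frac{\eta Y}S\int g\,d\nu\ge\frac{\eta Y}S.$$

Put $\omega=\eta/16$. For $\theta\in[-1,1]$, let

$$\pi_\theta=\tfrac14(|\tau|+\theta\tau)+\omega\,\delta_{y_*}+\omega'\delta_0,$$

where $\omega'\ge0$ makes the total mass $1$ and does not depend on $\theta$. Every $\pi_\theta$ has mean $\eta Y/2$.

Give symbols $1,\dots,K$ independent rates $y_i\sim\pi_\theta$, and give symbol $0$ the rate $y_0=\Lambda$. The expected total rate is $S$. Run for one unit of time. For large $D$ we have $\Lambda\ge2n+200$.

**The entropies differ.** Let $v_i=y_i/S$, $V=\sum_iv_i$ and $p_i=v_i/V$. The means of $\sum_if(v_i)$ under $\theta=1$ and $\theta=-1$ differ by at least

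$$\frac K2\cdot\frac{\eta Y}S\ge8\epsilon.$$

For $i\ge1$, the value $v_i$ is either zero or lies between $\epsilon/D$ and $O(\epsilon L^2/D)$. Since $\epsilon\ge1/D$, it follows that $0\le f(v_i)=O(\epsilon L^2\log D/D)$. So $\sum_if(v_i)$ has standard deviation $O(\epsilon L^2\log D/\sqrt D)$. Likewise $V$ has mean $1$ and standard deviation $O(\epsilon L^2/\sqrt D)$.

By (1),

$$\sum_if(v_i)=V^\alpha T+f(V)=T+O(|V-1|\log D)$$

when $|V-1|\le1/2$. Recall that $L=O(\log D)$. For large $D$, under each of the two priors, $T$ is therefore within $\epsilon$ of the mean of $\sum_if(v_i)$ with probability at least $0.99$.

The algorithm estimates $T$ within $e\epsilon<3\epsilon$. Thresholding its output gives an event whose probability $P(\theta)$ satisfies $|P(1)-P(-1)|\ge1/4$.

**The automaton cannot see the difference.** For integers $j\ge0$, define

$$h(j)=\frac1{4\omega}\int e^{y_*-y}(y/y_*)^j\,d\tau(y).$$

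The integrand is the likelihood ratio of a Poisson process of rate $y$ to one of rate $y_*$, on a path with $j$ points. Also $\pi_\theta\{y_*\}=\omega$ and $d\pi_\theta/d\theta=\tau/4$. Differentiating the product prior one coordinate at a time gives

$$P'(\theta)=\mathrm E_\theta\Big[\mathbf 1_{\text{event}}\sum_{i\ge1:\,y_i=y_*}h(X_i(1))\Big].\tag{7}$$

Let $X\sim\mathrm{Poisson}(y_*)$. Then $\mathrm Eh(X)=\frac1{4\omega}\int d\tau=0$ and $\mathrm Eh(X+1)=\frac1{4\omega}\int(y/y_*)\,d\tau=0$.

As a function of complex $y$, the integrand is bounded by $e^{2y_*}=e^{L/2}$ on $|y|\le y_*$, for every $j$. By Cauchy's estimates, on $[0,y_*/4]$ it is within $e^{L/2}4^{-L}\le2^{-L}$ of its Taylor polynomial of degree $L$. Since $\tau$ annihilates that polynomial, $|h(j)|\le2^{-L}/(2\omega)$.

Condition on all the rates, and apply (4) to (7) with one symbol in each group. This gives

$$|P'(\theta)|=O\big(L^{5/2}\,2^{-L}\sqrt{\min(\bar m,D)}\big).$$

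For large $C_2$ this is below $1/10$, which contradicts $|P(1)-P(-1)|\ge1/4$.

# F Proof of Lemma 7

Let $X_i$ count symbol $i$ in step 1. Put

$$b_i=\sum_{j=t}^{2t-1}c_j\mathbf 1\{i\text{ is absent from the first }j\text{ samples of step 2}\}.$$

By (5), $0\le b_i\le C$, and $\mathrm Eb_i\le C(1-p_i)^t$. The vectors $X$ and $b$ are independent. Since $p_i(1-p_i)^t\le1/t$,

$$\mathrm E\sum_iX_i^2b_i\le C\sum_i(tp_i+t^2p_i^2)(1-p_i)^t=O(t).\tag{8}$$

Note that $w\le\rho t\le2w$. The output is $\max(1,Y/w)/(\rho t)$ times the sum of $b_i$ over the kept samples. We average out the sources of randomness in turn.

*The reservoir.* Given the samples and $\mathcal B$, the mean is $Y_b/(\rho t)$, where $Y_b=\sum_{i\in\mathcal B}X_ib_i$. The conditional variance is at most $C\,YY_b/(w\rho^2t^2)$. By the pair probabilities of the window and (8),

$$\mathrm E[YY_b]=O(\rho^2t^2+\rho t)=O(w^2).$$

The contribution is $O(1/w)$.

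*The window.* Given the samples, the mean of $Y_b/(\rho t)$ is $t^{-1}\sum_iX_ib_i$. By (6) and (8), the contribution is $O(\rho t/(\rho t)^2)=O(1/w)$.

*Step 1.* Given $b$, we have an average of $t$ independent bounded variables with mean $\sum_ip_ib_i$. The contribution is $O(1/t)$.

*Step 2.* The mean of $\sum_ip_ib_i$ is $T_t$. Absence events for distinct symbols are negatively correlated, because $1-p_i-p_{i'}\le(1-p_i)(1-p_{i'})$. So the variance is at most $C\sum_ip_i^2(1-p_i)^t=O(1/t)$.

Since $w\le t$, the total variance is $O(1/w)$.

The reservoir is a multiset of at most $w$ numbers below $u$. Stored as a sorted list of gaps, it takes $O(w\log(2+u/w))=O(m+\log D)$ bits. Only a constant number of other registers are needed.

# G Proof of Lemma 8

We prove a bound that is used again in Appendix H.

*Suppose that between $t$ and $2t$ samples are read. Let $\Phi_i$ depend only on the positions at which symbol $i$ occurs, with $|\Phi_i|\le B$. Suppose $\Phi_i=0$ whenever $i$ occurs more than $l\ge1$ times in the first $t$ positions. Then $\rho^{-1}\sum_{i\in\mathcal B}\Phi_i$ has mean $\sum_i\mathrm E\Phi_i$, and*

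$$\mathrm{Var}\Big(\rho^{-1}\sum_{i\in\mathcal B}\Phi_i\Big)=O(lB^2q^2/u).\tag{9}$$

Fix $\mathcal B$ and resample one position. The value $\Phi_i$ can change only if $i$ is the old or the new symbol there, and $i$ occurs at most $l$ times at the other positions among the first $t$. This has probability at most

$$2p_i\Pr\big(\mathrm{Bin}(t-1,p_i)\le l\big)=2\sum_{r\le l}\frac{r+1}t\Pr\big(\mathrm{Bin}(t,p_i)=r+1\big)\le\frac{2(l+1)}t.$$

At most two of the $\Phi_i$ change, each by at most $2B$. By the Efron–Stein inequality, the conditional variance of $\sum_{i\in\mathcal B}\Phi_i$ is $O(lB^2u)$. By (6), its conditional mean has variance at most $2uB^2$. This proves (9).

For the singleton estimator, take

$$\Phi_i=\sum_{j=t}^{2t-1}\frac{c_j}{j+1}\mathbf 1\{i\text{ occurs exactly once in the first }j+1\text{ samples}\}.$$

Then $\mathrm E\Phi_i=\sum_jc_jp_i(1-p_i)^j$. By (5), bound (9) applies with $B=O(1/t)$ and $l=1$. The table takes $2m$ bits.

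# H Proof of Lemma 9

Since $U_j\le D/j$, the terms with $j>J$ sum to $O(DJ^{\Delta-1})=O(\epsilon^2/D)$. For the other terms, use

$$0\le e^{-jp}-(1-p)^j\le jp^2e^{-jp}\le1/j.$$

By (5), replacing $(1-p_i)^j$ by $e^{-jp_i}$ costs $O(1/N)$ in total. With $\lambda_i=Np_i$, it remains to estimate

$$\frac1N\sum_i\sum_{j=N}^Jc_j\,\lambda_ie^{-\lambda_i/y_j}.\tag{10}$$

Let $\mathcal L_r(\lambda)=\sum_x\binom rx(-\lambda)^x/x!$ be the Laguerre polynomial, and put $\mathcal E_r(\lambda)=e^{-\lambda}\mathcal L_r(\lambda)$. We use two classical facts [19]:

$$|\mathcal L_r(\lambda)|\le e^{\lambda/2}\quad(\lambda\ge0),\qquad\sum_r\mathcal L_r(\lambda)s^r=\frac{e^{-\lambda s/(1-s)}}{1-s}\quad(|s|<1).$$

Setting $s=1-y$ gives $e^{-\lambda/y}=\sum_ra_r(y)\mathcal E_r(\lambda)$. Differentiating in $y$ gives

$$\lambda e^{-\lambda/y}=\sum_ry^2a_r'(y)\,\mathcal E_r(\lambda).$$

So (10) equals $N^{-1}\sum_i\sum_r\gamma_r\mathcal E_r(\lambda_i)$.

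For $0<y\le1$ we have $y^2|a_r'(y)|\le Cy^2(1+ry)e^{-ry}$. By (5), the $c_j$ with $y_j$ in one dyadic interval sum to $O(1)$. Summing over dyadic intervals gives $|\gamma_r|=O((r+1)^{-2})$. Since $|\mathcal E_r|\le1$, dropping the terms with $r\ge L$ costs $O(D/(NL))$.

If $X\sim\mathrm{Poisson}(\lambda)$, then $\mathrm E\big[(-1)^X\binom rX\big]=\mathcal E_r(\lambda)$. So $\sum_i\mathrm E\Phi(X_i)$ would equal the truncated sum if the counts were Poisson.

The actual counts are binomial. The total variation distance between $\mathrm{Bin}(N,p_i)$ and $\mathrm{Poisson}(Np_i)$ is at most $p_i$ [4]. Since $|\Phi|=O(2^L/N)$, this adds a bias of $O(2^L/N)=O(D/(NL))$.

Finally, $\Phi(x)=0$ for $x\ge L$. By (9), the variance is

$$O\Big(\frac{L4^LD^2}{N^2\sqrt m}\Big)=O\Big(\frac{D^2}{N^2L^2}\Big),$$

because $4^L\le m^{1/4}$. The counters take $O(\sqrt m\log(L+1))$ bits. Each $\gamma_r$ can be recomputed when needed in $O(\log(D/\epsilon))$ bits.

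# I Proof of Theorem 3

Let $K=D/2$ and $R=(2n+200)/K=O(n/D)$. Draw $\xi_1,\dots,\xi_K$ independently and uniformly from $[-1,1]$. Give symbol $(i,x)$ the rate $(1+b_ix)/2$, where $b_i=\sigma\xi_i$ and $0\le\sigma\le5\delta$.

At $\sigma=0$ the distribution is uniform. At $\sigma=5\delta$ its distance from uniform is $\frac\sigma{2K}\sum_i|\xi_i|$, which is at least $\delta$ with probability $0.99$ for large $D$.

Let $W(b)$ be the acceptance probability and $P(\sigma)=\mathrm EW(\sigma\xi)$. Then $|P(5\delta)-P(0)|\ge1/4$. Integration by parts in each $\xi_i$ gives

$$P'(\sigma)=\frac\sigma2\,\mathrm E\sum_i(1-\xi_i^2)\,\partial_i^2W(\sigma\xi).$$

Fix $\xi$ and put $s_i(x)=x/(1+b_ix)$. Let $S_i(t)$ and $Q_i(t)$ be the sums of $s_i(x)$ and $s_i(x)^2$ over the arrivals $(i,x)$ up to time $t$. Differentiating the likelihood twice gives

$$\partial_i^2W=\mathrm E\big[\mathbf 1_{\text{accept}}\,(S_i(R)^2-Q_i(R))\big].$$

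Apply (3) with $h_i=(1-\xi_i^2)(S_i(R)^2-Q_i(R))$. Since $S_i$ is a mean-zero martingale, $\psi_{(i,x)}(t)=2(1-\xi_i^2)s_i(x)S_i(t)$. Hence

$$P'(\sigma)^2\le C\sigma^2\int_0^R\mathrm E\sum_i\mathrm E[S_i(t)\mid M_t,\xi]^2\,dt.$$

The jumps of $S_i$ are at most $2$ in size. Bernstein's inequality gives $\Pr(|S_i(t)|>z)\le2\exp(-c\min(z^2/R,z))$.

Truncate $S_i(t)$ at $z_0=C(R+\log D)$, and center both parts. The truncated part is sub-Gaussian with variance parameter $O(z_0)$, so it contributes $O(\bar mz_0)$ by Lemma 1. The remainders have total second moment $O(Dz_0^2e^{-cz_0})=O(1)$.

Thus $|P'(\sigma)|\le C\sigma\sqrt{\bar mR(R+\log D)}$. Integrating over $\sigma$ gives

$$\bar m\,R\,(R+\log D)\ge c/\delta^4,$$

which implies the theorem.
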